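# W\*-superrigidity for Bogoliubov crossed products of $q$-Araki–Woods factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q\neq0$, we classify the crossed products of $q$-Araki–Woods factors by Bogoliubov actions of countable groups, for all faithful mixing representations having a tempered tensor power. The factor remembers $q$, the group, its representation and the modular representation, and all stable isomorphisms are determined explicitly. No rigidity is assumed of the group. The result covers the regular representation of every infinite countable group and every faithful mixing representation of an infinite amenable group. In particular, the $q$-Gaussian crossed product by $\mathbb Z$ is a complete invariant of a mixing orthogonal transformation. We also compute outer automorphism groups and fundamental groups.

## 1. Introduction

The $q$-Gaussian algebras of Bożejko and Speicher [BS91, BKS97] and Hiai's $q$-Araki–Woods factors [Hi03] are built functorially from a real Hilbert space. An orthogonal representation $\pi$ of a group $G$ therefore induces an action on them, the *Bogoliubov action*, and a crossed product factor. We ask how much of $(q,G,\pi)$ this factor remembers.

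In the two classical cases it forgets a great deal. For $q=1$, free ergodic Gaussian actions of amenable groups all give the hyperfinite factor. For $q=0$, the regular representation of any infinite amenable group $G$ gives $L(G*\mathbb Z)\cong L\mathbb F_2$ [Dy93]. Likewise, $n$ copies of the regular representation of $\mathbb Z$ give $L\mathbb F_{n+1}$, and these factors are now known to be isomorphic [Op26]. Partial classification results for $q=0$ appear in [HS11, Ra12].

The case $0<|q|<1$ behaves differently in infinite dimension. Caspers [Ca23], building on [BCKW23], distinguished the $q$-Gaussian factor from the free one. Ding and Yang [DY26] proved that it remembers $q$. Isono [Is26] developed deformation/rigidity theory for the Bogoliubov crossed products and obtained strong solidity and non-isomorphism results for $q$-Araki–Woods factors. Junge, Longfield and Udrea [JLU14] proved orbit equivalence rigidity for a related construction. These results do not recover the acting group or its representation from a Bogoliubov crossed product. For Bernoulli actions, the group can be recovered from rigidity of the group [Po06] or from assumptions on the base algebra [Io07].

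We show that the $q$-commutation relations alone force a complete classification.

Consider a datum $(q,H_{\mathbb R},U,G,\pi)$, where $H_{\mathbb R}\ne0$ is a separable real Hilbert space, $U$ is a strongly continuous orthogonal representation of $\mathbb R$ on it, and $\pi:G\to\mathcal O(H_{\mathbb R})$ commutes with $U$. We call the datum *admissible* if

- $0<|q|<1$ and $G$ is countably infinite;
- $\pi$ is faithful and mixing;
- some tensor power of $\pi$ is tempered, that is, weakly contained in the regular representation.

The last condition is automatic when $G$ is amenable. Put
$$N=\Gamma_q(H_{\mathbb R},U)'',\qquad M=N\rtimes G,\qquad \mathbf M=M\,\overline\otimes\,\mathbb B(\ell^2).$$
Objects attached to a second datum carry the index $0$.

Suppose that $q_0=q$, that $\chi$ is a character of $G_0$, and that $O:H_{0,\mathbb R}\to H_{\mathbb R}$ is an orthogonal isomorphism with
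$$OU_{0,t}=U_tO,\qquad O\pi_0(h)=\pi(\delta(h))O$$
for a group isomorphism $\delta:G_0\to G$. There is then an isomorphism $\theta_{O,\chi}:M_0\to M$ given by
$$\theta_{O,\chi}(W_0(\xi))=W(O\xi),\qquad \theta_{O,\chi}(u^0_h)=\chi(h)u_{\delta(h)}.$$
Our main theorem says that there are essentially no others.

**Theorem A.** *Consider two admissible data and an isomorphism $\Theta:\mathbf M_0\to\mathbf M$. Then $q_0=q$, and*
$$\Theta=\operatorname{Ad}(w)\circ(\theta_{O,\chi}\otimes\mathrm{id})$$
*for some $O,\chi$ as above and a unitary $w\in\mathbf M$. Likewise, every isomorphism $M_0\to M$ equals $\operatorname{Ad}(w)\circ\theta_{O,\chi}$ for a unitary $w\in M$.*

The proof has three parts.

1. We show that the generators of $N_0$ have uniformly bounded length in $M$, and deduce that the two group algebras are stably unitarily conjugate. The generators of $N_0$ take the place that a property (T) subalgebra has in [Po06].
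2. We compare crossing numbers to show that the two length decompositions agree.
3. We show that the matrix coefficients relating the two one-particle spaces commute. A joint eigenvector produces $O$, $\delta$ and $\chi$.

The first part uses the following estimate. Enlarge $\mathbf M$ to $\widetilde{\mathbf M}$ by replacing $H_{\mathbb R}$ with infinitely many copies of itself. Let $\mathcal K_k\subset L^2(\widetilde{\mathbf M})$ be the $\mathbf M$-bimodule spanned by the words with at least $k$ letters outside the original copy.

**Theorem B.** *Let $G$ be countable and suppose that some tensor power of $\pi$ is tempered. Let $\omega$ be a positive functional on $\mathbf M\otimes_{\rm alg}\mathbf M^{\rm op}$ that is normal on $\mathbf M\otimes1$. Suppose that, for every $k$, it is a pointwise limit of vector functionals of $\mathcal K_k$. Then $|\omega(T)|\le\omega(1)\|T\|_{\min}$ for all $T$.*

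This is a counterpart of the AO-type properties in [Is26, Theorem A] and [DY26]. It holds at the von Neumann algebra level and requires neither amenability nor exactness of $G$.

Several ideas come from earlier work. The bimodules $\mathcal K_k$ were studied by Avsec [Av11]. The averaging tensors of Lemma 4.1 appear in [BKS97, BCKW23, DY26]. Recovering $q$ from two opposite inequalities and from the operator $1+q\Sigma$, with $\Sigma$ the flip, is due to [DY26]. The spectral gap and intertwining scheme is Popa's [Po06, Po08], and Proposition 3.3 is a variant of [Is26, Theorem B] without its relative commutant assumption. The last step is analogous to the vanishing of symmetric dual $2$-cocycles in [IPV13].

### Application 1: Arbitrary countable groups

**Corollary C.** *For an infinite countable group $G$ and $0<|q|<1$, let $M_q[G]=\Gamma_q(\ell^2_{\mathbb R}(G))''\rtimes G$ be the $\mathrm{II}_1$ factor associated with the regular representation. Then $M_{q_0}[G_0]\cong M_q[G]^t$ if and only if $t=1$, $q_0=q$ and $G_0\cong G$.*

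### Application 2: Crossed products by the integers

**Corollary D.** *Let $T$ and $T_0$ be mixing orthogonal transformations of nonzero separable real Hilbert spaces, and let $0<|q|,|q_0|<1$. The factors $\Gamma_q(H_{\mathbb R})''\rtimes_T\mathbb Z$ and $\Gamma_{q_0}(H_{0,\mathbb R})''\rtimes_{T_0}\mathbb Z$ are isomorphic if and only if $q=q_0$ and $T,T_0$ are orthogonally equivalent.*

Thus both the spectral measure class and the multiplicity function are invariants of the factor. By the examples above, this fails for $q=0$.

### Application 3: Symmetry groups

**Corollary E.** *For an admissible datum, let $\mathcal N$ be the group of orthogonal operators that commute with $U$ and normalize $\pi(G)$. Then*
$$\operatorname{Out}(M)\cong\operatorname{Char}(G)\rtimes\bigl(\mathcal N/\pi(G)\bigr).$$
*If $U$ is trivial, then the fundamental group of $M$ is $\{1\}$.*

Some hypothesis on $\pi$ is needed, since the trivial representation gives $N\,\overline\otimes\,LG$, which does not distinguish amenable icc groups. We do not treat $q=0$, non-discrete groups, or representations that are not admissible.

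## 2. Preliminaries

Inner products are linear in the second variable. On a standard form we write $\zeta y=Jy^*J\zeta$.

### 2.1. $q$-Araki–Woods factors

We use the conventions of [Is26, Section 2]. Let $H$ be the complexification of $H_{\mathbb R}$, and let $\mathcal F(H)=L^2(N)$ be its $q$-Fock space, with vacuum $\Omega$ and degree projections $P_n$. The left and right creation operators satisfy
$$[\ell(\xi),r(\eta)]=0,\qquad [\ell(\xi)^*,r(\eta)]=\langle\xi,\eta\rangle\sum_nq^nP_n.\tag{2.1}$$
For an orthonormal family $(\xi_i)$ we have $\sum_i\ell(\xi_i)\ell(\xi_i)^*\le(1-|q|)^{-1}$. The inner product in degree two is given by $1+q\Sigma$. On $H$, the modular conjugation is the complex conjugation and the modular group is $U_{-t}$. We write $S$ for the Tomita operator on $H$.

Let $H_a$ be the space of vectors with compact spectrum for $U$, and let $\mathcal F_a$ be the algebraic Fock space over it. For $\xi\in\mathcal F_a$ there are unique $W(\xi),\check W(\xi)\in N$ with
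$$W(\xi)\Omega=\xi=\Omega\,\check W(\xi).$$
Either family spans the same dense $*$-subalgebra $N_a$. For $\xi\in H_a$,
$$W(\xi)\zeta=(\ell(\xi)+\ell(S\xi)^*)\zeta,\qquad \zeta\,\check W(\xi)=(r(\xi)+r(S^*\xi)^*)\zeta.$$
The Wick formula shows that $W(\xi)\zeta=\xi\otimes\zeta$ for all $\xi\in\mathcal F_a$ whenever $\zeta$ is killed by all left annihilation operators. The same holds on the right.

### 2.2. Crossed products and bimodules

Put $A=LG$ and $\mathbf A=A\,\overline\otimes\,\mathbb B(\ell^2)$. The vacuum state gives a conditional expectation $E_{\mathbf A}:\mathbf M\to\mathbf A$. We have $L^2(\mathbf A)=\ell^2(G)\otimes\mathrm{HS}$, where $\mathrm{HS}$ denotes the Hilbert–Schmidt operators. A *polynomial* is a linear combination of elements $xu_g\otimes e_{ij}$ with $x\in N_a$.

For an admissible datum, $N$ is a factor [KSW23] and the Bogoliubov action $\sigma$ is outer [Is26, Corollary G]. Hence $N'\cap M=\mathbb C$.

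Let $\mathcal L$ be an $N$-bimodule with a covariant unitary representation $\rho$ of $G$. We make $[\mathcal L]=\mathcal L\otimes\ell^2(G)\otimes\mathrm{HS}$ into an $\mathbf M$-bimodule by
$$x(\zeta\otimes\delta_g)y=x\zeta\sigma_g(y)\otimes\delta_g,\qquad u_h(\zeta\otimes\delta_g)u_{h'}=\rho_h\zeta\otimes\delta_{hgh'},$$
with $\mathbb B(\ell^2)$ acting on $\mathrm{HS}$. If $L$ is a unitary representation of $G$, then $\mathcal L\otimes L$ is again such a bimodule, with $N$ acting on the first factor.

In particular, $L^2(\mathbf M)=[\mathcal F(H)]$. On this space $\ell(\xi)$ acts on the first factor, while $r(\eta)$ denotes the operator that acts as $r(\pi_g\eta)$ over $g$. The two actions of $\mathbf A$ preserve degrees, and so does $J$.

For $s\in[-1,1]$, second quantization gives a normal u.c.p. map $\Gamma(s)$ on $N$ and on $\mathbf M$ that multiplies words of length $n$ by $s^n$. The projection of $N$ onto words of length $n$ is normal and has completely bounded norm at most $C(q)(n+1)^2$, by [Av11] and the transference theorem of [ABW18]. It commutes with $\sigma$, so it extends to $\mathbf M$. Consequently, for $0<s<1$ and $x\in\mathbf M$, the element $\Gamma(s)(x)$ is a norm limit of elements of finite length. Also $\Gamma(s)(x)\to x$ $*$-strongly as $s\to1$.

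### 2.3. Malleable deformations

Let $\widetilde H=H\otimes\ell^2(\mathbb N_0)$, with basis vectors $\epsilon_j$ in the second factor. Identify $H$ with $H\otimes\epsilon_0$, and call letters in $\widetilde H\ominus H$ *outer*. We obtain algebras $\widetilde N\supset N$ and $\widetilde{\mathbf M}\supset\mathbf M$, a conditional expectation $E:\widetilde{\mathbf M}\to\mathbf M$, and its Jones projection $e$.

Rotation by $\theta$ in the $(\epsilon_0,\epsilon_1)$-plane induces $\alpha_\theta\in\operatorname{Aut}(\widetilde{\mathbf M})$. Its standard implementation $V_\theta$ fixes $L^2(\mathbf A)$ pointwise.

We recall the following from [Is26, Lemmas 3.1 and 4.1]. Let $\zeta\in L^2(\mathbf M)$ have degree $n$. Then $eV_\theta\zeta=(\cos\theta)^n\zeta$, and the component of $V_\theta\zeta$ with exactly $j$ outer letters has squared norm
$$\tbinom nj(\cos\theta)^{2(n-j)}(\sin\theta)^{2j}\|\zeta\|^2.\tag{2.2}$$
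Thus, for all $\zeta\in L^2(\mathbf M)$ and $|\theta|<\pi/2$,
$$\|V_\theta\zeta-\zeta\|^2=2\sum_n(1-\cos^n\theta)\|P_n\zeta\|^2\le2\|(1-e)V_\theta\zeta\|^2.\tag{2.3}$$
Call a bounded subset of $L^2(\mathbf M)$ *tight* if $P_{>n}\to0$ uniformly on it as $n\to\infty$. By (2.3), this is equivalent to $V_\theta\to1$ uniformly on it as $\theta\to0$.

### 2.4. Intertwining and mixing

We use Popa's intertwining theorem in the form of [HI17, Theorem 4.3]. Let $Q\subset z\mathbf Mz$ be a finite von Neumann subalgebra with expectation. Then one of the following holds.

- **(I)** There are a projection $f\in\mathbf A$, a normal unital homomorphism $\vartheta:Q\to f\mathbf Af$ whose range is with expectation, and a nonzero partial isometry $v\in z\mathbf Mf$ with $av=v\vartheta(a)$ for $a\in Q$.
- **(II)** There is a net of unitaries $a_\nu\in Q$ with $E_{\mathbf A}(xa_\nu y)\to0$ strongly for all $x,y\in\mathbf M$.

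No matrix amplification is needed in (I), because $\mathbf A$ is properly infinite.

**Lemma 2.1.** *Assume that $\pi$ is mixing.*

1. *If $(a_n)$ is a bounded weakly null sequence in $\mathbf A$ and $\zeta,\zeta'\in L^2(\mathbf M)\ominus L^2(\mathbf A)$, then $\sup_{b\in(\mathbf A)_1}|\langle\zeta',a_n\zeta b\rangle|\to0$.*
2. *Let $Q\subset f\mathbf Af$ be diffuse, finite and with expectation, and let $\vartheta:Q\to\mathbf A$ be a normal homomorphism. If $x\in\mathbf Mf$ satisfies $\vartheta(a)x=xa$ for all $a\in Q$, then $x\in\mathbf A$.*

*Proof.* (1) By density, take $\zeta=\zeta_1\check W(\eta)$ and $\zeta'=W(\eta')\zeta_2$. Here $\eta,\eta'\in\mathcal F_a\ominus\mathbb C\Omega$ and $\zeta_1,\zeta_2\in\ell^2(G)\otimes f_1\mathrm{HS}f_1$ for a finite rank projection $f_1$. The function $\phi(g)=\langle\eta',\mathcal F(\pi_g)\eta\rangle$ belongs to $c_0(G)$, and the supremum is at most $\|\zeta_2\|\,\|\phi\cdot(f_1a_n\zeta_1)\|$. This tends to zero because multiplication by $\phi$ is compact on $\ell^2(G)\otimes f_1\mathrm{HS}f_1$.

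(2) We may assume $E_{\mathbf A}(x)=0$. Compose a faithful trace on $Q$ with the expectation onto $Q$, and let $\zeta\in L^2(\mathbf A)$ implement the resulting state. It commutes with $Q$ and has support $f$. For a weakly null sequence of unitaries $a_n\in Q$ we have $\vartheta(a_n)x\zeta a_n^*=x\zeta$. By (1), $x\zeta=0$, so $x=0$. ∎

## 3. Primitive vectors and an AO-type estimate

### 3.1. Decomposition of Fock bimodules

For real unit vectors $v,w\in\ell^2(\mathbb N_0)$, let $\mathcal F_{v,w}$ be $\mathcal F(\widetilde H)$ with $N$ acting on the left through $H\otimes v$ and on the right through $H\otimes w$. A vector is *primitive* if it is killed by all $\ell(\xi\otimes v)^*$ and $r(\xi\otimes w)^*$ with $\xi\in H$. The primitive vectors of degree $k$ form a $G$-invariant subspace $\mathcal D_k\subset\widetilde H^{\otimes k}$.

Let $\mathcal G(s)$ be the sub-bimodule generated by $\Omega$ when $\langle v,w\rangle=s$. Its coefficient at $\Omega$ is $(x,y)\mapsto\langle\Omega,\Gamma(s)(x)\Omega y\rangle$, computed in $L^2(N)$.

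**Lemma 3.1.** *For $d\in\mathcal D_k$, $d'\in\mathcal D_{k'}$ and $x,y\in N$,*
$$\langle d',xdy\rangle=\langle d',d\rangle\,\bigl\langle\Omega,\Gamma(q^k\langle v,w\rangle)(x)\,\Omega\,y\bigr\rangle.$$
*Moreover, $\mathcal F_{v,w}\cong\bigoplus_{k\ge0}\mathcal G(q^k\langle v,w\rangle)\otimes\mathcal D_k$, equivariantly for $G$.*

*Proof.* By normality, assume that $x^*$ and $y$ are Wick words. Let $\xi=x^*\Omega$ and $\eta=\Omega y$ in $\mathcal F_{v,w}$, where $\xi$ is a simple tensor of degree $n$. Primitivity gives $x^*d'=\xi\otimes d'$ and $dy=d\otimes\eta$. By (2.1), for a letter $\xi_1\in H\otimes v$,
$$\ell(\xi_1)^*(d\otimes\eta)=q^k\,d\otimes\ell(\xi_1)^*\eta.$$
Apply this for the $n$ letters of $\xi$. Since $d'$ is killed by the right annihilation operators, only the term in which $\eta$ is completely contracted survives. Therefore
$$\langle\xi\otimes d',d\otimes\eta\rangle=q^{kn}\langle d',d\rangle\langle\xi,\eta\rangle,$$
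which is the stated formula. It shows that $x\Omega y\otimes d\mapsto xdy$ is an equivariant isometry on the direct sum.

We prove surjectivity by induction on the degree. The degree $n$ subspace is the closed span of $\mathcal D_n$ and of the vectors $\ell(\xi\otimes v)\zeta$ and $r(\xi\otimes w)\zeta$, with $\xi\in H_a$ and $\zeta$ of degree $n-1$. These vectors differ from $W(\xi)\zeta$ and $\zeta\check W(\xi)$ by vectors of degree $n-2$. ∎

We also need an ultrapower version. Let $\mathcal X$ be a Hilbert space ultrapower of $L^2(\mathbf M)$, and let $\mathcal X_k$ be the ultrapower of the degree $k$ subspace. Let $\mathcal P_k\subset\mathcal X_k$ consist of the vectors killed by all $\ell(\xi)^*$ and $r(\xi)^*$, $\xi\in H$. We again call these vectors primitive.

**Lemma 3.2.** *For $d\in\mathcal P_k$, $d'\in\mathcal P_{k'}$ and $x,y\in N_a$,*
$$\langle d',xdy\rangle=\langle d',m\,d\rangle,\qquad m(g)=\langle\Omega,\Gamma(q^k)(x)\,\Omega\,\sigma_g(y)\rangle,$$
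*where $m\in\ell^\infty(G)$ acts by multiplication. Moreover, $\bigoplus_k\mathcal X_k=\bigoplus_k\overline{\operatorname{span}}\,N_a\mathcal P_kN_a$.*

*Proof.* The proof of Lemma 3.1 used only (2.1) and the Wick formula. On $L^2(\mathbf M)$ these hold with $\langle\xi,\eta\rangle$ replaced by the function $g\mapsto\langle\xi,\pi_g\eta\rangle$, which commutes with all creation and annihilation operators. They are identities between fixed bounded operators, so they pass to $\mathcal X$. The same proof applies. ∎

### 3.2. Proof of Theorem B

Let $L$ be a tempered representation of $G$. Then the $\mathbf A$-bimodule $L\otimes L^2(\mathbf A)$ is weakly contained in the coarse one. Since $\mathcal G(0)$ is the coarse $N$-bimodule,
$$[\mathcal G(0)\otimes L]=L^2(\mathbf M)\otimes_{\mathbf A}\bigl(L\otimes L^2(\mathbf A)\bigr)\otimes_{\mathbf A}L^2(\mathbf M)$$
is weakly coarse as well. Lemma 3.1 and Fell absorption now show that $[\mathcal F_{\epsilon_1,\epsilon_0}\otimes L]$ is weakly coarse.

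Let $T=\sum_ix_i\otimes y_i^{\rm op}$, where the $x_i$ have length at most $n$.

**Claim.** *If $\pi^{\otimes k}$ is tempered, then*
$$\|T\|_{\mathbb B(\mathcal K_k)}\le\|T\|_{\min}+\tfrac\pi2\,n\,|q|^k\sum_i\|x_i\|\|y_i\|.$$

*Proof of Claim.* The words with at least $k$ outer letters span a sub-bimodule of $\mathcal F_{\epsilon_0,\epsilon_0}$ orthogonal to $\mathcal D_j$ for $j<k$. Hence
$$\mathcal K_k\subset\bigoplus_{j\ge k}[\mathcal G(q^j)\otimes\mathcal D_j].$$
Each $\mathcal D_j$ with $j\ge k$ is tempered.

Fix such a $j$, and choose $\theta\in(0,\pi)$ with $\cos\theta=q^j$. Then $|\theta-\pi/2|\le\frac\pi2|q|^k$. The $j$-th summand embeds in the $\widetilde{\mathbf M}$-bimodule $[\mathcal F(\widetilde H)\otimes\mathcal D_j]$, with $T$ acting as
$$T_\theta=\sum_i\alpha_\theta(x_i)\otimes y_i^{\rm op}.$$
By the first paragraph, $T_{\pi/2}$ has norm at most $\|T\|_{\min}$ on this space.

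For $\zeta\in L^2(\mathbf A)$ we have $\alpha_t(x_i)\zeta=V_t(x_i\zeta)$, and $x_i\zeta$ has degree at most $n$. Since $L^2(\mathbf A)$ is separating, $t\mapsto\alpha_t(x_i)$ is a trigonometric polynomial of degree at most $n$. Bernstein's inequality gives
$$\|\alpha_\theta(x_i)-\alpha_{\pi/2}(x_i)\|\le n\,|\theta-\pi/2|\,\|x_i\|.$$
This proves the claim. ∎

Letting $k\to\infty$, we get $|\omega(T)|\le\omega(1)\|T\|_{\min}$ whenever the $x_i$ have finite length. This persists when the $x_i$ are norm limits of such elements. For arbitrary $T$ and $0<s<1$, it follows that
$$|\omega((\Gamma(s)\otimes\mathrm{id})T)|\le\omega(1)\|(\Gamma(s)\otimes\mathrm{id})T\|_{\min}\le\omega(1)\|T\|_{\min}.$$
Finally, $|\omega(x\otimes y^{\rm op})|^2\le\omega(xx^*\otimes1)\,\omega(1)\,\|y\|^2$. Normality therefore lets us take $s\to1$. ∎

### 3.3. An obstruction to intertwining

**Proposition 3.3.** *Let $(a_\nu)$ be a bounded net in $\mathbf M$ with $E_{\mathbf A}(xa_\nu y)\to0$ strongly for all $x,y\in\mathbf M$. Assume that $\{a_\nu\zeta\}$ and $\{\zeta a_\nu\}$ are tight for every $\zeta\in L^2(\mathbf A)$. If $0<\theta<\pi/2$ and $\eta\in L^2(\widetilde{\mathbf M})$ satisfy $\alpha_\theta(a_\nu)\eta=\eta a_\nu$ for all $\nu$, then $\eta a_\nu\to0$.*

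*Proof.* Form the ultrapowers $\mathcal X\subset\widetilde{\mathcal X}$ of $L^2(\mathbf M)\subset L^2(\widetilde{\mathbf M})$ along any cofinal ultrafilter. Put
$$\mathcal Z_k=\overline{\operatorname{span}}\,\widetilde N_a\mathcal P_k\widetilde N_a.$$
Both $\mathcal P_k$ and $V_\theta\mathcal P_k$ are primitive for all letters of $\widetilde H$. Also $V_\theta$ commutes with $\ell^\infty(G)$, and $\langle d',V_\theta d\rangle=(\cos\theta)^k\langle d',d\rangle$ for $d,d'\in\mathcal P_k$.

Apply Lemma 3.2 to $\widetilde{\mathbf M}$. It shows that $xdy\mapsto xV_\theta(d)y$ defines an isometry $I$ on $\bigoplus_k\mathcal Z_k$, and that
$$\langle Y,IX\rangle=\sum_k(\cos\theta)^k\langle Y_k,X_k\rangle,\tag{3.1}$$
where $X_k,Y_k$ are the components in $\mathcal Z_k$.

Let $\zeta\in L^2(\mathbf A)$. By tightness, $(a_\nu\zeta)$ and $(\zeta a_\nu)$ lie in $\bigoplus_k\mathcal X_k$. The first vector is orthogonal to $N_a\mathcal P_0N_a$. Indeed, for $x,y\in N_a$, approximate $\zeta y$ by sums of vectors $x'\zeta'$ with $x'\in N_a$ and $\zeta'\in L^2(\mathbf A)$. The degree zero component of $xa_\nu x'\zeta'$ is $E_{\mathbf A}(xa_\nu x')\zeta'$, which tends to zero.

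By Lemma 3.2, for $y\in\widetilde N_a$ we obtain
$$(\alpha_\theta(a_\nu)\zeta y)=V_\theta\bigl((a_\nu\zeta)\bigr)y\in I\Bigl(\bigoplus_{k\ge1}\mathcal Z_k\Bigr),\qquad (y\zeta a_\nu)\in\bigoplus_{k\ge0}\mathcal Z_k.$$
The vectors $\zeta y$ are total in $L^2(\widetilde{\mathbf M})$, and so are the vectors $y\zeta$. Hence $Y=(\alpha_\theta(a_\nu)\eta)=(\eta a_\nu)$ belongs to both spaces. By (3.1), $\|Y\|^2\le\cos\theta\,\|Y\|^2$, so $Y=0$. ∎

## 4. Locating the group algebra

Fix two admissible data and identify $\mathbf M_0=\mathbf M$ through $\Theta$. Let $p\in\mathbf A_0$ be the first diagonal matrix unit of $\mathbf M_0$, so that $M_0=p\mathbf Mp$.

Let $\zeta_0\in pL^2(\mathbf M)p$ be the vacuum vector of $M_0$, and let $\varphi_0$ be its state. The vector $\zeta_0$ commutes with $A_0$. We regard $H_0$ as a subspace of $L^2(M_0)\subset L^2(\mathbf M)$. Degrees, tightness and $\alpha_\theta$ always refer to the datum without index.

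### 4.1. Tightness of the generators

A nonzero spectral subspace of $U_0$ is invariant under the mixing representation $\pi_0$, so it is infinite dimensional. Choose an orthonormal sequence $(\xi_i)$ in one that corresponds to a compact interval, and put
$$T_m=\frac1m\sum_{i=1}^mW_0(\xi_i)^*\otimes\check W_0(\xi_i)^{\rm op}.$$

**Lemma 4.1.** *We have $\langle\zeta_0,T_m\zeta_0\rangle=1$. There is a constant $C$ such that $\|T_m\|_{\min}\le Cm^{-1/2}$ and*
$$\limsup_n\|T_m\eta_n-q_0\eta_n\|\le Cm^{-1/2}$$
*for every weakly null sequence of unit vectors $\eta_n\in H_0$.*

*Proof.* The first assertion is immediate. In the Fock representation of $N_0$ we have $W_0(\xi_i)^*=\ell(\xi_i)^*+\ell(S_0\xi_i)$. The rows $(\ell(\xi_i))_i$ and $(\ell(S_0\xi_i))_i$ are bounded, as are the elements $\check W_0(\xi_i)$. The operator Cauchy–Schwarz inequality gives the bound on $\|T_m\|_{\min}$.

As $n\to\infty$,
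$$T_m\eta_n=q_0\eta_n+\frac1m\sum_{i=1}^mS_0\xi_i\otimes\eta_n\otimes\xi_i+o(1).$$
The middle term has norm $O(m^{-1/2})$. ∎

**Lemma 4.2.** *For every $\xi\in H_{0,a}$, the orbit $\pi_0(G_0)\xi$ is tight.*

*Proof.* Suppose not, and assume $\|\xi\|=1$. There are $c>0$ and $\eta_n=\pi_0(h_n)\xi$ with $\|P_{>n}\eta_n\|\ge c$. Then $h_n\to\infty$, so $\eta_n\to0$ weakly. Since $\eta_n=W_0(\eta_n)\zeta_0=\zeta_0\check W_0(\eta_n)$, there is a constant $C_1$ with
$$\|z\eta_n\|\le C_1\|z\zeta_0\|,\qquad\|\eta_nz\|\le C_1\|\zeta_0z\|\qquad(z\in\widetilde{\mathbf M}).\tag{4.1}$$

Fix $m$. By (4.1), we can choose $\theta\in(0,\pi/2)$ such that
$$\|T_mV_\theta\eta_n-V_\theta T_m\eta_n\|\le m^{-1/2}\quad\text{for all }n.$$
Let $\zeta_n$ be the projection of $V_\theta\eta_n$ onto $\mathcal K_{\lfloor\sqrt n\rfloor}$. By (2.2), $\liminf\|\zeta_n\|\ge c$.

Let $\omega$ be a cluster point of the vector functionals of the $\zeta_n$. By (4.1), $\omega(z^*z\otimes1)\le C_1^2\|\alpha_{-\theta}(z)\zeta_0\|^2$ for $z\in\mathbf M$. Thus $\omega$ is normal on $\mathbf M\otimes1$, and Theorem B applies. The projections onto the $\mathcal K_k$ commute with $T_m$, so Lemma 4.1 gives
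$$|q_0|c^2\le|q_0|\,\omega(1)\le|\omega(T_m)|+(C+1)m^{-1/2}\le(2C+1)m^{-1/2}.$$
This is impossible for large $m$, because $q_0\ne0$. ∎

**Lemma 4.3.** *The set $\{u^0_h\zeta_0:h\in G_0\}$ is tight.*

*Proof.* Suppose not. By (2.3), there are $c>0$, $\theta_n\to0$ and $u_n=u^0_{h_n}$ such that the vectors $\zeta_n=V_{\theta_n}(u_n\zeta_0)$ satisfy $\|(1-e)\zeta_n\|\ge c$. Write $\alpha_n=\alpha_{\theta_n}$ and $V_n=V_{\theta_n}$.

Since $u_n\zeta_0=\zeta_0u_n$, the vectors $\zeta_n$ and $V_n\zeta_0$ define the same state on $\widetilde{\mathbf M}$. These states converge in norm to the state of $\zeta_0$. Put
$$a_n=u_n^*\bigl(\alpha_n(u_n)-E(\alpha_n(u_n))\bigr)p\in p\widetilde{\mathbf M}p.$$
Then $\|a_n\|\le2$, $E(a_n)=0$, and $a_n\zeta_0=u_n^*(1-e)\zeta_n+o(1)$.

Let $\Phi:M_0\to M_0$ be the pointwise $\sigma$-weak limit, along a free ultrafilter, of the completely positive maps $\Phi_n(x)=E(a_n^*xa_n)$. For $x\ge0$,
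$$\varphi_0(\Phi(x))\le\lim\langle\zeta_n,u_nxu_n^*\zeta_n\rangle=\varphi_0(x).$$
Hence $\Phi$ is normal. Also $\varphi_0(\Phi(p))\ge c^2$.

**Claim.** *The map $\Phi$ is $N_0$-bimodular.*

*Proof of Claim.* Let $\xi\in H_{0,a}$, and put $x=W_0(\xi)$, $y=\check W_0(\xi)$ and $x_n=u_nxu_n^*$. Lemma 4.2 gives $(\alpha_n^{-1}(x_n)-x_n)\zeta_0\to0$. Also $\zeta_0(\alpha_n^{-1}(y)-y)\to0$. Using $u_n\zeta_0=\zeta_0u_n$, we obtain
$$x_n\zeta_n=V_n(x_nu_n\zeta_0)+o(1)=V_n(u_n\zeta_0y)+o(1)=\zeta_ny+o(1).$$
Applying $u_n^*(1-e)$ gives
$$xa_n\zeta_0=a_n\zeta_0y+o(1)=a_nx\zeta_0+o(1).$$
The vector $\zeta_0$ is separating for $p\widetilde{\mathbf M}p$, so $[x,a_n]\to0$ strongly. Thus $\Phi(zx)=\Phi(z)x$ for all $z\in M_0$. Normality and taking adjoints complete the proof of the claim. ∎

Since $N_0'\cap M_0=\mathbb C$, the claim implies $\Phi(u^0_h)\in\mathbb Cu^0_h$ for every $h$. Hence $\Psi=\Phi/\varphi_0(\Phi(p))$ is unital, preserves $\varphi_0$, and fixes $N_0$ pointwise. Define
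$$\omega_k(x\otimes y^{\rm op})=\langle\zeta_0,\Psi^k(pxp)\,\zeta_0\,y\rangle\qquad(x,y\in\mathbf M).$$

We show that $\omega_k$ is a pointwise limit of vector functionals of $\mathcal K_k$. Let $a_n^{(j)}$ be the copy of $a_n$ obtained by exchanging $\epsilon_1$ and $\epsilon_j$, and let
$$b=a^{(1)}_{n_1}a^{(2)}_{n_2}\cdots a^{(k)}_{n_k}.$$
The conditional expectations associated with sets of copies of $H$ form commuting squares. Therefore
$$E(b^*xb)=\Phi_{n_k}\circ\dots\circ\Phi_{n_1}(pxp)\qquad(x\in\mathbf M).$$
For the same reason, the expectation that omits the $j$-th copy kills $b$, for each $j=1,\dots,k$. So $b\zeta_0\in\mathcal K_k$. Take limits successively in $n_k,\dots,n_1$, using normality of $\Phi$, and rescale. This yields $\omega_k$.

We have $\omega_k(x\otimes1)=\varphi_0(pxp)$ for all $k$. Thus any cluster point $\omega$ of $(\omega_k)$ satisfies the hypotheses of Theorem B. But $\omega(T_m)=1$ for every $m$, which contradicts Lemma 4.1. ∎

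### 4.2. Unitary conjugacy

**Lemma 4.4.** *For every nonzero central projection $z\in A_0$, alternative (I) holds for $Q=A_0z$.*

*Proof.* Let $\eta_\theta$ be the vector of least norm in the closed convex hull of
$$\{\alpha_\theta(u^0_h)\,\zeta_0\,u_h^{0*}:h\in G_0\}.$$
Then $\alpha_\theta(a)\eta_\theta=\eta_\theta a$ for all $a\in A_0$. By Lemma 4.3, $\eta_\theta\to\zeta_0$ as $\theta\to0$. Moreover,
$$\|(\alpha_\theta(a)-a)\zeta_0\|\le2\|a\|\,\|\eta_\theta-\zeta_0\|\qquad(a\in A_0),$$
so $(A_0)_1\zeta_0$ is tight.

The vectors $\zeta_0y$, with $y$ a polynomial, are dense in $pL^2(\mathbf M)$, and a polynomial changes degrees by a bounded amount. Hence $(A_0)_1\zeta$ is tight for every $\zeta\in L^2(\mathbf M)$. Applying $J$ shows that $\zeta(A_0)_1$ is tight as well.

Choose $\theta\in(0,\pi/2)$ with $\eta_\theta z\ne0$. If (II) held with unitaries $a_\nu\in A_0z$, Proposition 3.3 would give $\|\eta_\theta z\|=\|\eta_\theta a_\nu\|\to0$, a contradiction. ∎

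**Proposition 4.5.** *After composing $\Theta$ with an inner automorphism, we have $\mathbf A_0=\mathbf A$, $L^2(\mathbf A_0)=L^2(\mathbf A)$ and $E_{\mathbf A_0}=E_{\mathbf A}$.*

*Proof.* Let $v,\vartheta$ be given by (I) for $A_0z$. The projection $vv^*$ commutes with $A_0z$, so Lemma 2.1(2) for the second datum shows that it is a central projection of $A_0$. The projection $v^*v$ commutes with the diffuse algebra $\vartheta(A_0z)$, so it lies in $\mathbf A$ by the same lemma for the first datum. Thus $v^*A_0v\subset\mathbf A$.

By maximality there are countably many such partial isometries $v_j$ with $\sum_jv_jv_j^*=p$. Let $e^0_{ii'}$ be the matrix units of $\mathbf M_0$, and choose isometries $s_{ij}\in\mathbf A$ with mutually orthogonal ranges. Then
$$s=\sum_{i,j}s_{ij}\,v_j^*\,e^0_{1i}$$
is an isometry with $s\mathbf A_0s^*\subset\mathbf A$. Exchanging the two data gives an isometry $t$ with $t\mathbf At^*\subset\mathbf A_0$.

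Apply Lemma 2.1(2) to $st(1\otimes e_{ii})$ and $Q=A\otimes e_{ii}$, for each $i$. It gives $st\in\mathbf A$, and similarly $ts\in\mathbf A_0$. Therefore
$$s^*\mathbf As=(ts)^*\,t\mathbf At^*\,(ts)\subset\mathbf A_0.$$
So $s\mathbf A_0s^*=f\mathbf Af$, where $f=ss^*$. Since $f\ge(st)(st)^*$, the projection $f$ is equivalent to $1$ in $\mathbf A$. This gives a unitary conjugating $\mathbf A_0$ onto $\mathbf A$.

Assume now that $\mathbf A_0=\mathbf A$. The vector $\zeta_0$ commutes with the unitaries $u^0_h$, which tend weakly to zero as $h\to\infty$. Lemma 2.1(1) gives $\zeta_0\in L^2(\mathbf A)$, and hence $L^2(\mathbf A_0)\subset L^2(\mathbf A)$. By symmetry the two spaces are equal, and so are the two conditional expectations. ∎

## 5. Recovering the length decomposition and the group

We keep the notation of Section 4 and assume the conclusion of Proposition 4.5.

### 5.1. Comparison of crossing numbers

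**Lemma 5.1.** *For every unit vector $\xi\in H_{0,a}$, we have $P_0\xi=0$ and*
$$q_0^2\le\sum_{k\ge1}q^{2k}\|P_k\xi\|^2.$$

*Proof.* The first assertion follows from $L^2(\mathbf A_0)=L^2(\mathbf A)$. Choose $h_n\to\infty$ in $G_0$, and put
$$u_n=u^0_{h_n},\qquad d_n=\pi_0(h_n)\xi=u_n\xi u_n^*.$$
Let $d=(d_n)\in\mathcal X$. Since $u_n\in\mathbf A$, we have $d=\sum_{k\ge1}d^k$ with $d^k\in\mathcal X_k$ and $\|d^k\|=\|P_k\xi\|$.

**Claim.** *Each $d^k$ is primitive.*

*Proof of Claim.* The operator $\ell(\eta)^*$ commutes with the right action of $\mathbf A$, and $J$ exchanges left and right annihilation operators. So it suffices to show that $\ell(\eta)^*u_n\zeta\to0$ for $\eta\in H$ and $\zeta\in pL^2(\mathbf M)$. We may take $\zeta=\zeta_0\check W(\eta')b$ with $\eta'\in\mathcal F_a$ and $b\in\mathbf A$. Then
$$\|\ell(\eta)^*u_n\zeta\|^2\le\|b\|^2\sum_{g\in G}\|\ell(\eta)^*\mathcal F(\pi_g)\eta'\|^2\,\|(u_n\zeta_0)(g)\|_{\rm HS}^2.$$
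The first factor in the sum belongs to $c_0(G)$, by mixing.

The unit vectors $u_n\zeta_0=\zeta_0u_n$ tend weakly to zero. For every finite rank projection $f\in\mathbb B(\ell^2)$,
$$\|(1-f)u_n\zeta_0\|=\|(1-f)\zeta_0\|,\qquad\|u_n\zeta_0(1-f)\|=\|\zeta_0(1-f)\|.$$
Hence $(u_n\zeta_0)(g)\to0$ in norm for each $g$. This proves the claim. ∎

Let $L$ be $\mathcal F(H)$ regarded only as a representation of $G$. Consider the bimodule
$$\mathcal Y=[\mathcal F(H)\otimes L]=\mathcal F(H)\otimes L^2(\mathbf M).$$
The isometry $\zeta\mapsto\hat\zeta=\Omega\otimes\zeta$ from $L^2(\mathbf M)$ into $\mathcal Y$ is $\mathbf A$-bimodular. For $z\in\mathbf M$,
$$\|z\hat\zeta\|^2=\langle\zeta,E_{\mathbf A}(z^*z)\zeta\rangle,\qquad\|\hat\zeta z\|^2=\langle\zeta,\zeta E_{\mathbf A}(zz^*)\rangle.\tag{5.1}$$
Let $D=\sum_{j,k}q^{jk}P_j\otimes P_k$ on $\mathcal Y$. We assert that, in the ultrapowers,
$$\langle dz',zd\rangle=\langle\hat dz',Dz\hat d\rangle\qquad(z,z'\in\mathbf M).\tag{5.2}$$

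First let $z=W(\eta)a$ and $z'=b\check W(\eta')$, where $\eta\in\mathcal F_a$ has degree $j$, $\eta'\in\mathcal F_a$, and $a,b\in\mathbf A$ are polynomials. The vectors $ad^k$ and $d^kb$ are primitive. By Lemma 3.2, both sides of (5.2) equal
$$\sum_kq^{jk}\langle d^kb,\phi\cdot ad^k\rangle,\qquad\phi(g)=\langle\mathcal F(\pi_g)\eta',\eta\rangle.$$
The estimate (4.1) holds for the $d_n$. Together with (5.1) and $\zeta_0\in L^2(\mathbf A)$, it shows that both sides of (5.2) are bounded by a constant times $\|\zeta_0z'\|\,\|z\zeta_0\|$. Polynomials are $*$-strongly dense, so (5.2) holds in general.

Now take $z=x=W_0(\xi)$ and $z'=y=\check W_0(\xi)$. In the Fock space of the second datum,
$$\langle dy,xd\rangle=\lim_n\langle d_n\otimes\xi,\xi\otimes d_n\rangle_{q_0}=q_0.$$
Since $E_{\mathbf A}=E_{\mathbf A_0}$, we have $E_{\mathbf A}(x)=0$ and $E_{\mathbf A}(x^*x)=E_{\mathbf A}(yy^*)=p$. Hence $\|\hat dy\|=1$ and $\|x\hat d^k\|=\|d^k\|$, and $x\hat d^k$ has no component of degree zero in the first factor of $\mathcal Y$. By (5.2),
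$$q_0^2\le\|Dx\hat d\|^2\le\sum_{k\ge1}q^{2k}\|d^k\|^2.\qquad∎$$

**Proposition 5.2.** *We have $|q_0|=|q|$, and the two degree decompositions of $L^2(\mathbf M)$ coincide.*

*Proof.* Lemma 5.1 gives $|q_0|\le|q|$, and equality follows by symmetry. The same lemma then forces $\xi=P_1\xi$ for all $\xi\in H_0$. The space $H_0$ generates the degree one subspace of the second datum as an $\mathbf A$-bimodule. So that subspace is contained in the range of $P_1$, and by symmetry they are equal.

Let $\xi\in H_{0,a}$, $\zeta\in L^2(\mathbf A)$, and let $\eta\in\mathcal F_a$ have degree $n$. Then
$$W_0(\xi)\bigl(\zeta\check W(\eta)\bigr)=\bigl(W_0(\xi)\zeta\bigr)\check W(\eta)$$
has degree at most $n+1$. Thus $W_0(\xi)$ raises degrees by at most one. It follows that a vector of degree at most $n$ for the second datum has degree at most $n$ for the first. Symmetry finishes the proof. ∎

### 5.2. Proof of Theorem A

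Let $f=1\otimes e_{11}\in\mathbf A$, and put
$$\mathcal H=fL^2(\mathbf M)p,\qquad\mathcal E=fL^2(\mathbf A)p.$$
The left action of $M$ and the right action of $M_0$ on $\mathcal H$ are each other's commutants. The same is true of $A$ and $A_0$ on $\mathcal E$. We have two Fock decompositions
$$\mathcal F_q(H)\otimes\mathcal E=\mathcal H=\mathcal E\otimes\mathcal F_{q_0}(H_0),$$
with left creation operators $\ell(\eta)$, $\eta\in H$, and right creation operators $r_0(\xi)$, $\xi\in H_0$. By Proposition 5.2 they define the same grading. Set
$$C(\eta,\xi)=\ell(\eta)^*r_0(\xi)|_{\mathcal E}\in\mathbb B(\mathcal E).$$
These operators are the matrix coefficients of the unitary $X:H_0\otimes\mathcal E\to H\otimes\mathcal E$ that identifies the two descriptions of the degree one subspace.

**Claim 1.** *We have $q_0=q$, and the $C(\eta,\xi)$ generate an abelian von Neumann algebra $\mathcal Z$.*

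*Proof.* For $\eta\in H_a$ and $\xi\in H_{0,a}$, the operators $\ell(\eta)+\ell(S\eta)^*$ and $r_0(\xi)+r_0(S_0^*\xi)^*$ commute. The part of their commutator that raises degrees by two, and the part that preserves $\mathcal E$, give
$$[\ell(\eta),r_0(\xi)]=0,\qquad C(S\eta,\xi)=C(\eta,S_0^*\xi)^*.\tag{5.3}$$
For an orthonormal basis $(\eta_j)$ of $H$ and $\zeta\in\mathcal E$, the first relation yields
$$r_0(\xi_2)r_0(\xi_1)\zeta=\sum_{j,l}\ell(\eta_j)\ell(\eta_l)\,C(\eta_l,\xi_2)\,C(\eta_j,\xi_1)\,\zeta.$$
Thus the two descriptions of degree two are identified by
$$X_2=X_{23}X_{13}:H_0\otimes H_0\otimes\mathcal E\to H\otimes H\otimes\mathcal E.$$
This operator is unitary for the ordinary tensor product norms. It also preserves the deformed norms, so
$$X_2^*(1+q\Sigma)X_2=1+q_0\Sigma.$$
Hence $\Sigma X_2=\varepsilon X_2\Sigma$, where $\varepsilon=q_0/q=\pm1$. In terms of coefficients,
$$C(\eta,\xi)\,C(\eta',\xi')=\varepsilon\,C(\eta',\xi')\,C(\eta,\xi).$$
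By (5.3), the coefficients with $\eta\in H_a$ and $\xi\in H_{0,a}$ form a self-adjoint family. If $\varepsilon=-1$, each of them would satisfy $C^*C=-CC^*$ and so vanish. This is impossible, since $X$ is unitary. Thus $\varepsilon=1$, and the claim follows. ∎

**Claim 2.** *The algebra generated by $\mathcal Z$ and $A$ acts irreducibly on $\mathcal E$.*

*Proof.* An operator in its commutant is right multiplication by some $b\in A_0$. On $\mathcal H$, this operator commutes with all $\ell(\eta)$. Since it also commutes with the $C(\eta,\xi)$, we get
$$\zeta\,b\,\check W_0(\xi)=\zeta\,\check W_0(\xi)\,b\qquad(\zeta\in\mathcal E,\ \xi\in H_{0,a}).$$
The subspace $\mathcal E$ is separating for the right action of $M_0$. Hence $b\in N_0'\cap M_0=\mathbb C$. ∎

By Claim 1, $X$ is a measurable field of unitaries $H_0\to H$ over the spectrum of $\mathcal Z$. It therefore defines a spectral measure $\mathsf E$ with values in $\mathcal Z$ on the Polish space $\mathcal U(H_0,H)$, such that
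$$C(\eta,\xi)=\int\langle\eta,O\xi\rangle\,d\mathsf E(O).$$
Since $u_gC(\eta,\xi)u_g^*=C(\pi_g\eta,\xi)$, we have $u_g\mathsf E(B)u_g^*=\mathsf E(\pi_gB)$ for all Borel sets $B$.

Because $\pi$ is faithful and mixing, $\pi(G)$ is a discrete subgroup of $\mathcal U(H)$. So $\mathcal U(H_0,H)$ is covered by countably many open sets, each of which has pairwise disjoint translates under $G$. One of them gives a nonzero projection $z\in\mathcal Z$ with $zu_gz=0$ for all $g\neq1$.

By Claim 2,
$$\mathbb B(z\mathcal E)=z(\mathcal Z\vee A)z=\mathcal Zz.$$
This algebra is abelian, so $z$ has rank one. Let $v$ be a unit vector in its range. There is $O\in\mathcal U(H_0,H)$ with
$$C(\eta,\xi)v=\langle\eta,O\xi\rangle v,\qquad\text{that is,}\qquad r_0(\xi)v=\ell(O\xi)v.\tag{5.4}$$
By Claim 2 again, $(u_gv)_{g\in G}$ is an orthonormal basis of $\mathcal E$. It consists of joint eigenvectors for $\mathcal Z$, with the distinct eigenvalues $\pi_gO$.

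For $h\in G_0$, the vector $vu^0_h$ is a joint eigenvector with eigenvalue $O\pi_0(h)$. Hence there are $\delta(h)\in G$ and $\chi(h)\in\mathbb T$ with
$$O\pi_0(h)=\pi(\delta(h))O,\qquad vu^0_h=\chi(h)u_{\delta(h)}v.\tag{5.5}$$
Faithfulness of the two representations shows that $\delta$ is an injective homomorphism. Then $\chi$ is a character.

The map $x\Omega\mapsto xv$ is a unitary of left $M$-modules from $L^2(M)$ onto $\mathcal H$. It transports the right action of $M_0$ to an isomorphism $\theta:M_0\to M$. By (5.4) and (5.5),
$$\Omega\,\theta(\check W_0(\xi))=O\xi\quad(\xi\in H_{0,a}),\qquad\theta(u^0_h)=\chi(h)u_{\delta(h)}.$$

The grading and the injectivity of $\delta$ give $\langle v,vx\rangle=\varphi_0(x)$ for all $x\in M_0$. So $\theta$ preserves the vacuum states. Its standard implementation therefore intertwines the modular conjugations and the modular groups, and it restricts to $O$ on $H_0$. It follows that $O$ is real, that it intertwines $U_0$ and $U$, and that $\theta(W_0(\xi))=W(O\xi)$. Since $\theta$ is onto, so is $\delta$. Thus $\theta=\theta_{O,\chi}$.

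We have shown that the $M$-$M_0$ bimodule associated with $\Theta$ is isomorphic to the one associated with $\theta_{O,\chi}$. The inner modification made in Proposition 4.5 does not change the isomorphism class of this bimodule. Two isomorphisms, or two stable isomorphisms, with isomorphic bimodules differ by an inner automorphism. This proves both assertions. ∎

## 6. Proofs of Corollaries C, D and E

*Proof of Corollary C.* The regular representation of an infinite group is faithful, mixing and tempered. An isomorphism $M_{q_0}[G_0]\cong M_q[G]^t$ induces a stable isomorphism that scales the canonical traces by $t$. By Theorem A, we have $q_0=q$ and $G_0\cong G$, and every stable isomorphism preserves the canonical traces. So $t=1$. The converse is clear. ∎

*Proof of Corollary D.* A mixing representation of $\mathbb Z$ on a nonzero space is faithful and tempered. By Theorem A, the factors are isomorphic exactly when $q_0=q$ and $T_0$ is orthogonally equivalent to $T$ or to $T^{-1}$. The spectral data of an orthogonal transformation are invariant under complex conjugation, so $T$ and $T^{-1}$ are orthogonally equivalent. ∎

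*Proof of Corollary E.* The automorphisms $\theta_{O,\chi}$ form a group isomorphic to $\operatorname{Char}(G)\rtimes\mathcal N$. By Theorem A, this group maps onto $\operatorname{Out}(M)$. We have $\theta_{\pi_g,1}=\operatorname{Ad}(u_g)$.

Conversely, suppose that $\theta_{O,\chi}=\operatorname{Ad}(w)$. Then $w$ normalizes $A$, so $w\in A$ by Lemma 2.1(2). Write $w=\sum_gc_gu_g$. The relation $wW(\xi)=W(O\xi)w$ gives $c_g(\pi_g\xi-O\xi)=0$ for all $g$ and $\xi$. By faithfulness exactly one $c_g$ is nonzero, and hence $(O,\chi)=(\pi_g,1)$. This computes $\operatorname{Out}(M)$.

If $U$ is trivial, Theorem A shows that every automorphism of $\mathbf M$ preserves the trace. The fundamental group of $M$ is therefore trivial. ∎
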